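\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\NN}{N_{\mathcal N}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{\bf Remark}

\title{On the P\'olya inequality for the Neumann problem
with an explicit boundary term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W_1(\la)$ and $W_2(\la)$ be the volume term and the boundary term
in Weyl's formula for the Neumann counting function $\NN(\Om,\la)$
of a domain $\Om\subset\R^d$.
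P\'olya's conjecture asserts that $\NN\ge W_1$.
We show that $\NN\ge W_1-\kappa_d W_2$ for every bounded Lipschitz domain
and every $\la>0$. Here $\kappa_2<0.76$, $\kappa_3<0.94$,
and $\kappa_d<2^{1/4}$ in all dimensions.
No Lipschitz constant and no topological assumption enters the estimate.
\footnote{Keywords: P\'olya conjecture, Neumann problem, Weyl's law,
matrix Pr\"ufer angle.}
\end{abstract}

\section{Formulation of the result}

Let $d\ge2$. For a bounded Lipschitz domain $\Om\subset\R^d$ with outer unit
normal $\nu$, the Neumann problem
$$
-\Delta u=\mu u\ \text{ in }\Om,\qquad
\partial_\nu u=0\ \text{ on }\partial\Om
$$
has eigenvalues $0=\mu_1<\mu_2\le\mu_3\le\dots$, repeated according to
multiplicity. We put
$$
\NN(\Om,\la)=\#\{k:\mu_k<\la\},\qquad C_d=\frac{\omega_d}{(2\pi)^d},
$$
where $\omega_d$ is the volume of the unit ball of $\R^d$.
The two terms in Weyl's formula for $\NN(\Om,\la)$ are
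$$
W_1(\la)=C_d\,|\Om|\,\la^{d/2},\qquad
W_2(\la)=\tfrac14\,C_{d-1}\,|\partial\Om|\,\la^{(d-1)/2}.
$$
P\'olya's conjecture \cite{P1} is the assertion that
\begin{equation}\label{polya}
\NN(\Om,\la)\ge W_1(\la)\qquad\text{for every $\Om$ and every }\la>0.
\end{equation}

The earlier results closest to ours are the following.
\begin{itemize}
\item Inequality \eqref{polya} holds for tiling domains \cite{P2,Kel},
for balls \cite{FLPS,FLPS2,Li}, for annuli and spherical shells \cite{DS,Li2},
and for certain products and perforated domains \cite{Lap,HW,HJLW}.
\item Kr\"oger \cite{Kr} obtained $\NN\ge\frac2{d+2}W_1$ for all domains.
Filonov \cite{F} obtained a larger coefficient for convex planar domains,
and observed that his method gives no improvement for $d\ge3$.
\item Tang and Wang \cite{TW} proved \eqref{polya} for simply connected
planar Lipschitz domains.
\item Ji \cite{Ji} proved the conjectured eigenvalue bound for $d\ge6$
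in an explicit initial range of indices.
\item For a fixed smooth domain, $\NN-W_1=O(\la^{(d-1)/2})$, see \cite{See}.
For a fixed Lipschitz domain, the classical bracketing method gives
$O(\la^{(d-1)/2}\log\la)$, see \cite{NS}.
The constants in both estimates depend on the domain.
Frank and Larson \cite{FL} proved two-term asymptotics on Lipschitz domains
for Riesz means of positive order.
\end{itemize}

We do not prove \eqref{polya}, even for convex domains in $\R^3$.
We prove that it can fail by at most a fixed multiple of $W_2$,
and that this multiple is close to one in every dimension.

\begin{theorem}\label{main}
Let $\Om\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain.
For every unit vector $e$ and every $\la>0$,
\begin{equation}\label{dir}
\NN(\Om,\la)\ge W_1(\la)
-\frac{2^{1/4}}4\,C_{d-1}\,\la^{(d-1)/2}
\int_{\partial\Om}\sqrt{1-(\nu\cdot e)^2}\;dS .
\end{equation}
Consequently,
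\begin{equation}\label{iso}
\NN(\Om,\la)\ge W_1(\la)-\kappa_d\,W_2(\la),\qquad
\kappa_d=\frac{2^{1/4}\,\Gamma(\frac d2)^2}
{\Gamma(\frac{d-1}2)\,\Gamma(\frac{d+1}2)}<2^{1/4}.
\end{equation}
\end{theorem}

The numerical values are
$$
\kappa_2=\frac{2^{5/4}}\pi\approx0.757,\qquad
\kappa_3=\frac{2^{1/4}\pi}4\approx0.934,\qquad 2^{1/4}\approx1.189 .
$$
Thus, for $d=2$ and $d=3$, the largest possible deficit in \eqref{polya}
is smaller than the surplus $W_2$ that Weyl's formula predicts.
In these two dimensions \eqref{iso} gives
$$
\NN(\Om,\la)\ge\frac{|\Om|\,\la}{4\pi}-0.061\,|\partial\Om|\sqrt\la
\quad\text{and}\quad
\NN(\Om,\la)\ge\frac{|\Om|\,\la^{3/2}}{6\pi^2}-0.019\,|\partial\Om|\,\la .
$$
The domain may have any number of holes.
Theorem \ref{rough} below is a version for arbitrary bounded open sets.

\begin{rem}
Put $a_d=\kappa_dC_{d-1}/(4C_d)$, so that $a_2<0.758$ and $a_3<1.101$.
The individual eigenvalues satisfy
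$$
\sqrt{\mu_{l+1}}\le\left(\frac l{C_d|\Om|}\right)^{1/d}
+a_d\,\frac{|\partial\Om|}{|\Om|},\qquad l\ge1 .
$$
The first summand is the bound conjectured by P\'olya.
To check the inequality, call the two summands $k_0$ and $\delta$,
and let $k=\sqrt{\mu_{l+1}}$.
Since $\NN(\Om,k^2)\le l$, estimate \eqref{iso} gives
$k^{d-1}(k-\delta)\le k_0^d$. This excludes $k>k_0+\delta$.

A convex domain of inradius $r$ satisfies $r|\partial\Om|\le d|\Om|$.
For such a domain we therefore have
$$
\NN(\Om,\la)\ge\left(1-\frac{d\,a_d}{r\sqrt\la}\right)W_1(\la).
$$
\end{rem}

The trial functions in our proof are combinations of plane waves,
as in \cite{Kr}, but only in $d-1$ variables.
Their coefficients are arbitrary functions of the last variable.
This leads to a one-dimensional operator with a matrix potential,
in the spirit of Laptev and Weidl \cite{LW}.
We count its negative eigenvalues by the classical matrix Pr\"ufer angle,
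see \cite[Chapter 10]{At}.
Tang and Wang \cite{TW} also count eigenvalues by the phase of a unitary
operator, which they obtain by transport along the boundary curve.
The main point here is Lemma \ref{lmatrix}:
if the angle is normalized by the missing component of the wave vector,
then its speed is at least the Weyl term minus a boundary integral.

\section{Lemmas}

For a Hermitian matrix $A$, let $\Tr A_+$ be the sum of its positive
eigenvalues. We have
\begin{equation}\label{max}
\Tr A_+=\max_{0\le S\le I}\Tr(SA).
\end{equation}
Hence the function $A\mapsto\Tr A_+$ is monotone, subadditive,
positively homogeneous and invariant under unitary conjugation.

\begin{lemma}\label{lprufer}
Let $\tau$ be a positive definite $M\times M$ matrix.
Let $Q$ be a bounded measurable function on $[a,b]$ whose values are
Hermitian $M\times M$ matrices, and put $\widehat Q=\tau^{-1/2}Q\tau^{-1/2}$.
Let $m$ be the number of negative eigenvalues $z$, with multiplicity, of
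\begin{equation}\label{ode}
-v''-Qv=zv,\qquad v'(a)=v'(b)=0 .
\end{equation}
Then
$$
\pi m\ge\int_a^b\Bigl(\Tr\widehat Q(t)
-\Tr\bigl(\widehat Q(t)-\tau\bigr)_+\Bigr)\,dt .
$$
\end{lemma}

\begin{proof}
For real $z$ let $Y(t,z)$ be the matrix solution of
$$
Y''=-(Q+z)Y,\qquad Y(a)=I,\quad Y'(a)=0,
$$
and put
$$
X=\tau^{1/2}Y,\qquad Z=\tau^{-1/2}Y',\qquad E_\pm=X\pm iZ .
$$
The matrix $Y^*Y'-Y'^*Y$ is constant in $t$, so it vanishes.
Thus $X^*Z=Z^*X$, and
$$
E_+^*E_+=E_-^*E_-=G:=X^*X+Z^*Z .
$$
Uniqueness for the Cauchy problem gives $G>0$.
Therefore $U=E_-E_+^{-1}$ is unitary. Moreover $E_\pm G^{-1}E_\pm^*=I$,
and adding these two identities we obtain
\begin{equation}\label{sum}
XG^{-1}X^*+ZG^{-1}Z^*=I .
\end{equation}
If a dot denotes the derivative with respect to either $t$ or $z$, then
\begin{equation}\label{dot}
E_+^*\,(U^*\dot U)\,E_+=E_-^*\dot E_--E_+^*\dot E_+
=2i\,\bigl(Y'^*\dot Y-Y^*\dot Y'\bigr).
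\end{equation}
Define a continuous real function $\varphi(t,z)$ by
$\det U=e^{2i\varphi}$ and $\varphi(a,z)=0$.
We estimate $\varphi(b,0)$ from both sides.

First let $z=0$, and put $S=ZG^{-1}Z^*$. By \eqref{sum}, $0\le S\le I$.
Formulas \eqref{dot} and \eqref{sum} give
$$
\partial_t\varphi=\Tr\bigl(G^{-1}(Y'^*Y'+Y^*QY)\bigr)
=\Tr(\tau S)+\Tr\bigl(\widehat Q(I-S)\bigr)
=\Tr\widehat Q-\Tr\bigl(S(\widehat Q-\tau)\bigr).
$$
In view of \eqref{max}, the number $\varphi(b,0)$ is at least the integral
in the statement.

It remains to show that $\varphi(b,0)\le\pi m$.
Choose $z_0<0$ with $Q+z_0\le-I$ on $[a,b]$. For $z=z_0$,
$$
(X^*Z)'=(Y^*Y')'\ge Y'^*Y'+Y^*Y>0 .
$$
So $X$ is invertible on $[a,b]$, and the Hermitian matrix $R=ZX^{-1}$
is positive definite for $t>a$.
Since $U=(I-iR)(I+iR)^{-1}$, we have $\varphi(t,z_0)=-\Tr\arctan R$.

The unitary matrix $U(b,z)$ depends analytically on the real parameter $z$.
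Its eigenvalues can therefore be written as $e^{2i\theta_j(z)}$,
$j=1,\dots,M$, with real analytic $\theta_j$.
We normalize them by $\theta_j(z_0)\in(-\pi/2,0)$.
Then $\sum_j\theta_j(z)=\varphi(b,z)$ for $z=z_0$, and by continuity for all $z$.

When the dot denotes $\partial_z$, we have
$(Y'^*\dot Y-Y^*\dot Y')'=Y^*Y$.
So the right side of \eqref{dot} at $t=b$ equals $2i\int_a^bY^*Y\,dt$,
and every $\theta_j$ is strictly increasing.
Next, $U-I=-2iZE_+^{-1}$. Hence the number of indices $j$ with
$\theta_j(z)\in\pi\Z$ equals $\dim\ker Y'(b,z)$,
which is the multiplicity of $z$ as an eigenvalue of \eqref{ode}.
There are no eigenvalues in $(-\infty,z_0]$. We conclude that
$$
m=\sum_{j=1}^M\#\{l\in\Z:\ 0\le\pi l<\theta_j(0)\}
\ge\frac1\pi\sum_{j=1}^M\theta_j(0)=\frac{\varphi(b,0)}\pi .
$$
\end{proof}

Put $n=d-1$. Let $\eta_1,\dots,\eta_M$ be distinct points of the open
unit ball of $\R^n$. Assume that this set of points is invariant under
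permutations and sign changes of the coordinates. Put
$$
\tau_j=\sqrt{1-|\eta_j|^2},
$$
so that $(\eta_j,\tau_j)$ is a unit vector of $\R^d$.
For a real function $g\in L_1(\R^n)$ define the Hermitian matrix $D[g]$ by
\begin{equation}\label{D}
D[g]_{jk}=\frac{1-\eta_j\cdot\eta_k-\tau_j\tau_k}{\sqrt{\tau_j\tau_k}}
\int_{\R^n}g(y)\,e^{i(\eta_k-\eta_j)\cdot y}\,dy .
\end{equation}

\begin{lemma}\label{lmatrix}
Let
$$
\alpha=\Bigl(\frac\pi{8n}\sum_j\tau_j^{-1/2}
\sum_k|\eta_k|^2\tau_k^{-3/2}\Bigr)^{1/2},\qquad
\beta=\sum_j\tau_j^{-1}.
$$
For real $\rho\in C_0^\infty(\R^n)$ and real $g\in L_1(\R^n)$,
$$
\Tr D[\rho]_+\le\alpha\,\|\nabla\rho\|_{L_1},\qquad
\Tr D[g]_+\le\beta\,\|g\|_{L_1}.
$$
\end{lemma}

\begin{proof}
Multiplying the entries of a matrix by $e^{i(\eta_k-\eta_j)\cdot y}$
amounts to conjugating it by the unitary matrix
$V(y)=\diag(e^{i\eta_j\cdot y})$.
The fraction in \eqref{D} is the difference of two non-negative matrices,
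with entries
$$
\frac1{\sqrt{\tau_j\tau_k}}\qquad\text{and}\qquad
\frac{\eta_j\cdot\eta_k+\tau_j\tau_k}{\sqrt{\tau_j\tau_k}} .
$$
Both have trace $\beta$. This proves the second inequality.

For the first inequality, the relation $|\eta_j|^2=1-\tau_j^2$ gives
$$
(\eta_k-\eta_j)\cdot(\tau_j\eta_k-\tau_k\eta_j)
=(\tau_j+\tau_k)\,(1-\eta_j\cdot\eta_k-\tau_j\tau_k).
$$
Substitute this into \eqref{D} and integrate by parts. We obtain
\begin{equation}\label{parts}
D[\rho]=\int_{\R^n}V(y)^*\,K\bigl(\nabla\rho(y)\bigr)\,V(y)\,dy,\qquad
K(p)_{jk}=\frac{i\,p\cdot(\tau_j\eta_k-\tau_k\eta_j)}
{(\tau_j+\tau_k)\sqrt{\tau_j\tau_k}} .
\end{equation}
Fix $p\in\R^n$. For $s>0$ define real column vectors $f(s)$ and $h(s)$ by
$$
f_j(s)=\tau_j^{1/2}e^{-s\tau_j},\qquad
h_j(s)=(p\cdot\eta_j)\,\tau_j^{-1/2}e^{-s\tau_j}.
$$
Then
$$
K(p)=\int_0^\infty i\,\bigl(fh^{\top}-hf^{\top}\bigr)\,ds .
$$
The only possible non-zero eigenvalues of the integrand are
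$\pm\sqrt{|f|^2|h|^2-(f\cdot h)^2}$. Therefore
$$
\Tr K(p)_+\le\int_0^\infty|f||h|\,ds
\le\Bigl(\int_0^\infty s^{1/2}|f|^2\,ds\Bigr)^{1/2}
\Bigl(\int_0^\infty s^{-1/2}|h|^2\,ds\Bigr)^{1/2}.
$$
The two integrals on the right equal
$$
\frac{\sqrt\pi}{2^{5/2}}\sum_j\tau_j^{-1/2}
\qquad\text{and}\qquad
\frac{\sqrt\pi}{2^{1/2}}\sum_k(p\cdot\eta_k)^2\tau_k^{-3/2}.
$$
By the symmetry of the set $\{\eta_k\}$, the last sum equals
$n^{-1}|p|^2\sum_k|\eta_k|^2\tau_k^{-3/2}$.
Thus $\Tr K(p)_+\le\alpha|p|$, and \eqref{parts} completes the proof.
\end{proof}

\begin{lemma}\label{lint}
Let $B$ be the unit ball of $\R^n$, $n=d-1$, and let
$\tau(\eta)=\sqrt{1-|\eta|^2}$. Then
$$
\int_B\tau\,d\eta=\frac{\omega_d}2,\qquad
\int_B\frac{d\eta}\tau=\frac{d\,\omega_d}2,
$$
$$
\Bigl(\frac\pi{8n}\int_B\tau^{-1/2}d\eta
\int_B|\eta|^2\tau^{-3/2}d\eta\Bigr)^{1/2}\le2^{-7/4}\,\pi\,\omega_n .
$$
\end{lemma}

\begin{proof}
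The first integral is the volume of a half-ball in $\R^d$,
and the second is the area of a hemisphere. For $\gamma>-1$,
$$
\int_B\tau^{2\gamma}d\eta
=\frac{\pi^{n/2}\,\Gamma(\gamma+1)}{\Gamma(\gamma+1+\frac n2)},\qquad
\frac1n\int_B|\eta|^2\tau^{2\gamma}d\eta
=\frac{\pi^{n/2}\,\Gamma(\gamma+1)}{2\,\Gamma(\gamma+2+\frac n2)} .
$$
Take $\gamma=-\frac14$ in the first formula and $\gamma=-\frac34$ in the second.
Since $\Gamma(\frac14)\Gamma(\frac34)=\pi\sqrt2$,
the square of the expression to be estimated is
$$
\frac{\pi^2}{8\sqrt2}\cdot
\frac{\pi^n}{\Gamma(\frac n2+\frac34)\,\Gamma(\frac n2+\frac54)}
\le\frac{\pi^2}{8\sqrt2}\cdot\frac{\pi^n}{\Gamma(\frac n2+1)^2}
=2^{-7/2}\pi^2\omega_n^2 .
$$
The inequality follows from the convexity of $\log\Gamma$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We begin with an estimate that requires no regularity of the boundary.
For a bounded open set $\Om$, define $\NN(\Om,\la)$ as the supremum of
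the dimensions of the subspaces of $W_2^1(\Om)$ whose non-zero elements satisfy
$$
\int_\Om|\nabla u|^2dx<\la\int_\Om|u|^2dx .
$$
For Lipschitz domains this agrees with the earlier definition,
by the min-max principle.
Write $x=(y,t)\in\R^n\times\R$, and let $\chi$ be the indicator function of $\Om$.

\begin{theorem}\label{rough}
Let $\Om\subset\R^d$, $d\ge2$, be a bounded open set.
For every real $\rho\in C_0^\infty(\R^d)$ and every $\la>0$,
\begin{align*}
\NN(\Om,\la)\ge C_d|\Om|\la^{d/2}
&-2^{-7/4}C_{d-1}\la^{(d-1)/2}\,\|\nabla_y\rho\|_{L_1(\R^d)}\\
&-d\,C_d\la^{d/2}\,\|\chi-\rho\|_{L_1(\R^d)} .
\end{align*}
\end{theorem}

\begin{proof}
After a dilation we may assume that $\la=1$.
Fix $r\in(0,1)$, and choose $a$, $b$ and $L$ so that
$$
\Om\subset(-L/2,L/2)^n\times(a,b).
$$
Let $\eta_1,\dots,\eta_M$ be the points of the lattice $\frac{2\pi}L\Z^n$
with $|\eta_j|\le r$. This set has the symmetry required in Lemma \ref{lmatrix}.
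Put $\tau=\diag(\tau_j)$, and define Hermitian matrices $T(t)$ and $Q(t)$ by
$$
T(t)_{jk}=L^{-n}\int_{\R^n}\chi(y,t)\,e^{i(\eta_k-\eta_j)\cdot y}\,dy,\qquad
Q(t)_{jk}=(1-\eta_j\cdot\eta_k)\,T(t)_{jk}.
$$
The functions $L^{-n/2}e^{i\eta_j\cdot y}$ are orthonormal on $(-L/2,L/2)^n$,
and $T(t)$ is their Gram matrix on a subset of this cube. Hence
\begin{equation}\label{T}
0\le T(t)\le I .
\end{equation}

To a vector function $v\in W_2^1((a,b);\mathbb C^M)$ assign the trial function
$$
u(y,t)=L^{-n/2}\sum_{j=1}^Mv_j(t)\,e^{i\eta_j\cdot y},\qquad(y,t)\in\Om .
$$
It belongs to $W_2^1(\Om)$, and \eqref{T} gives
\begin{align*}
\int_\Om\bigl(|\nabla u|^2-|u|^2\bigr)dx
&=\int_a^b\bigl(\langle Tv',v'\rangle-\langle Qv,v\rangle\bigr)dt\\
&\le\int_a^b\bigl(|v'|^2-\langle Qv,v\rangle\bigr)dt .
\end{align*}
The last integral is the quadratic form of problem \eqref{ode}.
It is negative definite on a subspace of dimension $m$,
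where $m$ is as in Lemma \ref{lprufer}.
For every non-zero $v$ in that subspace the first integral is negative too.
In particular $u\ne0$, so the map $v\mapsto u$ is injective there. Thus
\begin{equation}\label{Nm}
\NN(\Om,1)\ge m .
\end{equation}

We apply Lemma \ref{lprufer} with the matrix $\tau$ chosen above.
Since $Q_{jj}=\tau_j^2\,T_{jj}$, we have
\begin{equation}\label{vol}
\int_a^b\Tr\widehat Q(t)\,dt=|\Om|\,L^{-n}\sum_j\tau_j .
\end{equation}
By \eqref{T} and \eqref{D},
$$
\widehat Q(t)-\tau\le\widehat Q(t)-\tau^{1/2}T(t)\,\tau^{1/2}
=L^{-n}D[\chi(\cdot,t)] .
$$
Write $\chi=\rho+(\chi-\rho)$, apply Lemma \ref{lmatrix} to each summand,
and integrate in $t$. This gives
\begin{equation}\label{err}
\int_a^b\Tr\bigl(\widehat Q(t)-\tau\bigr)_+dt
\le L^{-n}\alpha\,\|\nabla_y\rho\|_{L_1(\R^d)}
+L^{-n}\beta\,\|\chi-\rho\|_{L_1(\R^d)} .
\end{equation}
From Lemma \ref{lprufer} and \eqref{Nm}--\eqref{err} we obtain
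$$
\pi\,\NN(\Om,1)\ge|\Om|\,L^{-n}\sum_j\tau_j
-L^{-n}\alpha\,\|\nabla_y\rho\|_{L_1}-L^{-n}\beta\,\|\chi-\rho\|_{L_1}.
$$

Now let $L\to\infty$. For every continuous function $F$ on $\{|\eta|\le r\}$,
$$
L^{-n}\sum_jF(\eta_j)\to(2\pi)^{-n}\int_{|\eta|\le r}F(\eta)\,d\eta .
$$
This applies to all the sums above, including those in $\alpha$ and $\beta$,
because $r<1$. Then let $r\to1$. By Lemma \ref{lint},
$$
\pi(2\pi)^n\NN(\Om,1)\ge\frac{\omega_d}2\,|\Om|
-2^{-7/4}\pi\,\omega_n\,\|\nabla_y\rho\|_{L_1}
-\frac{d\,\omega_d}2\,\|\chi-\rho\|_{L_1}.
$$
Division by $\pi(2\pi)^n$ gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose coordinates in which $e$ is the direction of the $t$ axis.
Let $\nu'$ be the projection of $\nu$ on the $y$ hyperplane,
so that $|\nu'|=\sqrt{1-(\nu\cdot e)^2}$.
Let $\psi_\varepsilon$ be a non-negative mollifier and put
$\rho_\varepsilon=\chi*\psi_\varepsilon$.
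Then $\|\chi-\rho_\varepsilon\|_{L_1}\to0$ as $\varepsilon\to0$.
By the divergence theorem,
$$
\nabla_y\rho_\varepsilon(x)
=-\int_{\partial\Om}\psi_\varepsilon(x-x')\,\nu'(x')\,dS(x'),
\qquad\text{so}\qquad
\|\nabla_y\rho_\varepsilon\|_{L_1}\le\int_{\partial\Om}|\nu'|\,dS .
$$
Apply Theorem \ref{rough} to $\rho_\varepsilon$ and let $\varepsilon\to0$.
This proves \eqref{dir}.

For a fixed unit vector $\nu$, the mean of $\sqrt{1-(\nu\cdot e)^2}$
over all unit vectors $e$ is
$$
\frac{\int_0^\pi\sin^{d-1}\theta\,d\theta}{\int_0^\pi\sin^{d-2}\theta\,d\theta}
=\frac{\Gamma(\frac d2)^2}{\Gamma(\frac{d-1}2)\,\Gamma(\frac{d+1}2)}<1 .
$$
Averaging \eqref{dir} over $e$ therefore gives \eqref{iso}.
\end{proof}

\begin{rem}
Theorem \ref{rough} also covers sets of infinite perimeter.
Suppose that $0<\sigma\le1$ and
$\|\chi(\cdot+h)-\chi\|_{L_1}\le A|h|^\sigma$ for all $h\in\R^d$.
Since $\int\psi_\varepsilon=1$ and $\int\nabla\psi_\varepsilon=0$, we have
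$$
\|\chi-\rho_\varepsilon\|_{L_1}\le cA\varepsilon^\sigma,\qquad
\|\nabla\rho_\varepsilon\|_{L_1}\le cA\varepsilon^{\sigma-1}.
$$
The choice $\varepsilon=\la^{-1/2}$ gives
$$
\NN(\Om,\la)\ge C_d|\Om|\la^{d/2}-c'A\,\la^{(d-\sigma)/2}
\qquad\text{for all }\la>0,
$$
where $c$ and $c'$ depend only on $d$.
\end{rem}

\begin{rem}
We do not claim that $\kappa_d$ is optimal.
P\'olya's conjecture says that it can be replaced by zero.
Lemma \ref{lprufer} uses the least favourable matrix $S$ at each value of $t$,
and so it does not detect the positive contribution $W_2$ of the boundary.
A proof of \eqref{polya} along these lines would need information
on how $S$ varies with $t$.
\end{rem}

\end{document}
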